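\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[letterpaper,margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem*{theoremint}{Theorem}
\newtheorem*{corint}{Corollary}
\theoremstyle{remark}
\newtheorem*{setting}{Setting and notation}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Oo}{\mathscr{O}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
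\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\gh}{\mathrm{gh}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Out}{Out}

\begin{document}

\title{Geometric origin and unitarity of twisted conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the WZW connection on conformal blocks attached to a Galois covering of curves whose group acts on a simple Lie algebra. We show that it is of geometric origin. Up to a line bundle and an \'etale change of base, twisted conformal blocks embed horizontally in the holomorphic forms of top degree on a family of smooth projective varieties. The finite group, its action, the ramification, the genus and the level are arbitrary. As a consequence the projective monodromy on Hurwitz stacks is unitary, with an invariant metric given by convergent integrals, and its adjoint representation is integral.
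\end{abstract}

\maketitle

\section{Introduction}

Tsuchiya, Ueno and Yamada \cite{TUY} attached to a simple Lie algebra $\g$ and a level $\ell$ vector bundles of \emph{conformal blocks} on moduli of pointed curves, together with a projectively flat connection. Damiolini \cite{Dam} replaced $\g$ by the sheaf of Lie algebras $\h=(q_*\Oo_{\Xt}\otimes\g)^\Gamma$, where $q\colon\Xt\to X$ is a Galois covering whose group $\Gamma$ has prime order and acts on $\g$. She obtained projectively flat bundles on Hurwitz stacks, and Hong and Kumar \cite{HK} extended the theory to every finite group. Later work has focused on the ranks of these bundles \cite{DM} and on their relation to line bundles on moduli of parahoric torsors \cite{HK,DHG}; see \cite{Survey} for a survey.

This paper concerns the connection. Its definition uses infinite dimensional representations, and does not reveal whether it preserves a metric or a lattice, or whether its solutions are periods. The last property is the one that makes Hodge theory and arithmetic available when conformal blocks are used to study Hurwitz stacks. We obtain all three from the following statement (Theorem \ref{thm-main}).

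\begin{theoremint}
Let $\VV^\dagger$ be a bundle of twisted conformal blocks attached to a family of $\Gamma$-coverings of smooth curves over $S$. After a dominant \'etale base change there are a smooth projective family $f\colon Z\to S$ of some relative dimension $N$, a line bundle with connection $\mathcal N$, and a horizontal embedding
\[
\VV^\dagger\otimes\mathcal N\hookrightarrow f_*\Omega^N_{Z/S}\subset R^Nf_*\CC\otimes\Oo_S .
\]
\end{theoremint}

The fibres of $f$ compactify finite coverings of configuration spaces of $X$. We make no assumption on $\Gamma$; in particular it need not preserve a Borel subalgebra of $\g$. The consequences are collected in Corollary \ref{cor-main}.

\begin{corint}
The projective monodromy of $\VV^\dagger$ is unitary. Over a dense open subset of $S$, the local system $\End(\VV^\dagger)$ is a direct summand of the cohomology of a smooth projective family. It is defined over the ring of integers of a number field.
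\end{corint}

For trivial $\Gamma$ in genus zero, the relation with Gauss--Manin connections was found by Schechtman and Varchenko \cite{SV} and developed in \cite{FSV}. Gaw\k{e}dzki proposed integral formulas for the invariant metric, also in higher genus \cite{Gaw}. Their convergence in genus zero, and with it the genus zero untwisted case of the theorem, is due to Ramadas \cite{Ram} for $\mathfrak{sl}_2$ and to Belkale \cite{Bel} for every $\g$; see also \cite{Loo,BFM}. We follow their strategy of constructing a horizontal map to forms of top degree and proving that these forms are square integrable. On the side of quantum groups there are the realization of \cite{BFS} by sheaves on configuration spaces, Kirillov's inner product \cite{Kir}, and Godfard's geometric construction of the $\mathrm{SO}(3)$ theories in every genus \cite{God1}. Godfard also shows by a rigidity argument that modular functors carry Hodge structures \cite{God2}, but that argument produces no varieties.

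We now outline the proof. The explicit hypergeometric formulas of genus zero are not available, and at the branch points we must deal with twisted affine Lie algebras. In Section \ref{sec-prelim} we show that the projective connection depends only on the Lie algebra $\h$ over the punctured curve. This reduces an arbitrary action of $\Gamma$ to an action by diagram automorphisms. In Section \ref{sec-coset} we add free fermions. The $N=2$ algebra of Kazama and Suzuki \cite{KS} then gives a $\Gamma$-invariant homotopy between the total Virasoro algebra and the Virasoro algebra of the Cartan currents. In Section \ref{sec-abelian} we prove that the Cartan part of a conformal block is a theta function on a Prym variety, and that these theta functions have finite monodromy. In Section \ref{sec-forms} we define the forms as correlation functions of screening currents. They are horizontal by the descent equations of topological field theory \cite{DVV}. They are square integrable by the positivity of the Laplacian of the $N=2$ algebra, which treats diagonals and branch points in the same way.

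We do not characterize the image of the embedding, and the family $Z$ depends on auxiliary choices.

\begin{setting} We work over $\CC$ with the following data.
\begin{itemize}
\item A simple Lie algebra $\g=\n^-\oplus\ft\oplus\n^+$ with simple roots $\alpha_i$, Chevalley generators $e_i,f_i$, root lattice $Q$, coroot lattice $Q^\vee$, Weyl vector $\rho$ and dual Coxeter number $h^\vee$.
\item The invariant form $(\,|\,)$ for which long roots have square length $2$. It identifies $\ft$ with $\ft^*$.
\item A level $\ell\in\ZZ_{>0}$. We set $\kappa:=\ell+h^\vee$.
\item A finite group $\Gamma$ acting on $\g$ by automorphisms.
\end{itemize}
\end{setting}

\section{Preliminaries on twisted conformal blocks}\label{sec-prelim}

\subsection{The sheaf of covacua and its connection}

Let $S$ be a smooth connected variety. Let $X\to S$ be a family of smooth connected projective curves with disjoint sections $x_1,\dots,x_n$, where $n\geq1$, and let $X^*$ be their complement. Let $q\colon\Xt\to X$ be a $\Gamma$-covering by a family of smooth connected curves, \'etale over $X^*$, and set $\Xt^*:=q^{-1}(X^*)$. As in \cite{HK}, all the branch points are marked.

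By \emph{shrinking} $S$ we mean replacing it with a non empty connected \'etale $S$-scheme. After shrinking, $S$ is affine and $x_i$ has a lift to $\Xt$ whose stabilizer is generated by an element $\sigma_i$ of order $m_i$. We fix a coordinate $t_i$ at $x_i$ such that $t_i^{1/m_i}$ is a coordinate at the lift.

Set $\h:=(q_*\Oo_{\Xt}\otimes\g)^\Gamma$. We write $\h_\Aa$ for its sections over $X^*$, and $\h_{\Ll_i}$ for its sections over the punctured formal neighbourhood of $x_i$. The cocycle $\Res_{x_i}(da|b)$ defines a central extension of $\h_{\Ll_i}$, which is a twisted affine Lie algebra. Let $\Hh_i$ be an irreducible integrable highest weight module of level $\ell$ over it. The sheaf of \emph{covacua} is
\[
\VV:=\h_\Aa\big\backslash(\Hh_1\otimes\dots\otimes\Hh_n\otimes\Oo_S),
\]
and its dual $\VV^\dagger$ is the sheaf of \emph{conformal blocks}.

Given Virasoro operators $L_m$, we define $L(v)$ for a Laurent vector field $v$ by $L(-t^{m+1}d/dt)=L_m$. Let $\partial$ be a vector field on $S$ and let $D$ be a lift of it to $X^*$. Near $x_i$ we have $D=\partial+v_i$ with $v_i=D(t_i)\,d/dt_i$. Set $L(v):=\sum_iL(v_i)$, the $i$-th term acting on the $i$-th factor. For a constant vector $a$ put
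\begin{equation}\label{eq-conn}
(\nabla_\partial\Psi)(a):=\partial(\Psi(a))-\Psi(L(v)a).
\end{equation}
By \cite{Dam,HK}, the sheaf $\VV^\dagger$ is a vector bundle of finite rank, and \eqref{eq-conn} with the Sugawara operators defines a projectively flat connection on it. Both are unchanged if we mark a further unramified point with the vacuum module $L_\ell(\g)$.

Our goal is the following.

\begin{thm}\label{thm-main}
After shrinking $S$ and choosing a connection representing the projective one, there exist a smooth projective morphism $f\colon Z\to S$ of pure relative dimension $N$, a holomorphic line bundle with connection $\mathcal N$ on $S$, and a horizontal, fibrewise injective map
\[
\VV^\dagger\otimes\mathcal N\to R^Nf_*\CC\otimes\Oo_S
\]
whose image is contained in $f_*\Omega^N_{Z/S}$.
\end{thm}

We assume from now on that $\VV\neq0$.

\subsection{Reduction to diagram automorphisms}

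Composing $\Gamma\to\Out(\g)$ with the splitting defined by the Chevalley generators gives a second action of $\Gamma$ on $\g$. Let $\h^0$ be the corresponding sheaf of Lie algebras.

\begin{prop}\label{prop-pinned}
After shrinking $S$ and adding marked points, $\VV$ is isomorphic, as a bundle with projective connection, to a sheaf of covacua attached to $\h^0$.
\end{prop}

\proof
Over the function field of the geometric generic fibre of $X$, the algebra $\h$ is an inner form of $\h^0$. This field has cohomological dimension one, so the two forms are isomorphic by \cite[Theorem 1.9]{St}. We spread out an isomorphism, shrink $S$, and mark with the vacuum module the points where it degenerates. We can then identify $\h$ with $\h^0$ over $X^*$.

This Lie algebra has two flat connections $d$ and $d^0$ by derivations. All its $\Oo$-linear derivations are inner, so $d=d^0+\mathrm{ad}(\eta)$ for an $\h$-valued one-form $\eta$ on the total space $X^*$. The two cocycles on $\h_{\Ll_i}$ differ by the coboundary $\Res_{x_i}(\eta|[a,b])$. This identifies the two central extensions. By the residue theorem, the identification respects the embeddings of $\h_\Aa$.

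Iwahori subalgebras are conjugate under the loop group, which acts projectively on $\Hh_i$. Hence over each point of $S$ the module $\Hh_i$ is also an integrable highest weight module of level $\ell$ for $\h^0$. After shrinking we choose a highest weight vector over $S$, which identifies $\Hh_i\otimes\Oo_S$ with a constant family $\Hh^0_i\otimes\Oo_S$. The two sheaves of covacua now coincide.

Consider the two operators $\partial+L(v_i)$ on this module. They have the same symbol, and they implement the derivations $d_D$ and $d_D^0$ of $\h_{\Ll_i}$. Since $\h_{\Ll_i}$ is perfect, a derivation has at most one lift to the central extension which kills the centre. By Schur's lemma the two operators differ by the action of $\eta(D)$ plus a function on $S$. Finally $\eta(D)$ lies in $\h_\Aa$, so it acts by zero on covacua.
\endproof

From now on $\Gamma$ acts by diagram automorphisms. Adding further points, we also assume that $x_1$ is unramified with $\Hh_1=L_\ell(\g)$, and that there is a function $z$ on $X^*$ which is a local coordinate at every point of every fibre. We always use the lift $D$ with $D(z)=0$, so that \eqref{eq-conn} is a connection with scalar curvature.

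\subsection{Correlation functions}

Besides $L_\ell(\g)$ we will use free fermions, a Heisenberg algebra, and tensor products of these. Let $U$ be such a conformal vertex superalgebra with its $\Gamma$-action, and let $M_i$ be $\sigma_i$-twisted $U$-modules. A \emph{block} is a linear form on $\bigotimes M_i$ killed by those modes of the generating fields which come from $\Gamma$-invariant sections over $\Xt^*$.

Let $C_K\to S$ be the space of $K$-tuples $(y_1,\dots,y_K)$ of points in a fibre of $\Xt^*$ with distinct images in $X$. We set $z_j:=z(y_j)$ and use $z-z_j$ as coordinate at $y_j$, unless another is specified. We need the following standard facts. See \cite[Chapters 9, 10, 17]{FBZ}, and \cite{FS,Sz} for twisted modules; odd fields only add the usual signs.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} A block $\Phi$ extends uniquely when we add points $y_1,\dots,y_K$ carrying the module $U$. For fixed vectors, the function $\Phi(m\otimes a_1\otimes\dots\otimes a_K)$ is regular on $C_K$, and it is unchanged if $(a_j,y_j)$ is replaced with $(\gamma a_j,\gamma y_j)$. When some $y_j$ approach another point, its expansion in a local coordinate $t$ is obtained by applying the operators $Y(a_j,t(y_j))$ at that point.
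\item\label{B2} The block $\Phi$ satisfies the residue identities for all fields of $U$, not only for the generators. In particular, if $a\in U^\Gamma$ is primary of conformal weight one, then $\Phi$ is killed by the sum over all points of the operators $a_{(0)}$.
\item\label{B3} Formula \eqref{eq-conn} defines a connection with scalar curvature on blocks, compatible with \ref{B1}. When the $y_j$ are regarded as marked points over the base $C_K$, the operator $L(v)$ attached to $\partial/\partial z_j$ is $L_{-1}$ acting at $y_j$.
\end{enumerate}

\section{The supersymmetric coset}\label{sec-coset}

This section is local. We construct the vectors to be inserted at the marked and at the moving points.

\subsection{The Kazama--Suzuki construction}

Let $\p:=\n^+\oplus\n^-$. Let $\Ff$ be the vertex superalgebra generated by odd fields $\psi^x$ for $x\in\p$, with $\psi^x(z)\psi^y(w)\sim(x|y)/(z-w)$. Its standard conformal vector $T^\Ff$ gives weight $1/2$ to the $\psi^x$. The \emph{ghost number} is $1$ on $\psi^{\n^-}$ and $-1$ on $\psi^{\n^+}$, and we denote its current by $\gh$. Set
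\[
\W:=L_\ell(\g)\otimes\Ff .
\]
The diagonal action of $h\in\ft$ is given by a current $\hat h$. These currents generate a Heisenberg algebra $\Pi\subset\W$ of level $\kappa$, with standard conformal vector $T^\Pi$. By \emph{weight} we mean an eigenvalue of their zero modes. A weight vector killed by their positive modes is called \emph{$\Pi$-primary}. Set
\[
T^c:=T^{\mathrm{Sug}}+T^\Ff-T^\Pi,\qquad J:=\gh+\tfrac2\kappa\hat\rho .
\]

\begin{thm}[\cite{KS}; see also \cite{HT}]\label{thm-KS}
Let $G^\pm\in\W$ be the BRST currents of $\n^\pm$, suitably normalized, of ghost number $\pm1$. Then $T^c,J,G^+,G^-$ commute with $\Pi$ and generate an $N=2$ superconformal algebra. In particular $\{G^\pm_r,G^\pm_s\}=0$ and
\[
\{G^+_r,G^-_s\}=2L^c_{r+s}+(r-s)J_{r+s}+\tfrac c3\bigl(r^2-\tfrac14\bigr)\delta_{r,-s}.
\]
For the positive definite Hermitian form of $\W$, the adjoint of $G^+_r$ is $G^-_{-r}$.
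\end{thm}

We recall the defining property of the BRST current of $\n^-$. For $x\in\n^-$, the vector $G^-_{-1/2}\psi^x$ is a fixed non zero multiple of a current $\hat x=x+x^\Ff$. The modes of the $\hat x$ give a diagonal action of $\n^-[t,t^{-1}]$ on $L_\ell(\g)\otimes\Ff$, and $[\hat x_m,\psi^y_r]=\psi^{[x,y]}_{m+r}$ for $y\in\n^-$.

We now perform the topological twist, setting
\[
T^\tp:=T^c+\tfrac12\partial J,\qquad T^\ab:=T^\Pi-\tfrac1\kappa\partial\hat\rho,\qquad
T:=T^\tp+T^\ab=T^{\mathrm{Sug}}+T^\Ff+\tfrac12\partial\gh .
\]
We use $T$ as the conformal vector of $\W$ and $T^\ab$ as that of $\Pi$. Then $\psi^{\n^-}$ and $\psi^{\n^+}$ have conformal weights $0$ and $1$, so that no spin structure is needed, and $G^+$ is primary of conformal weight one. With $\dd:=G^+_{-1/2}$ and $G_m:=\frac12G^-_{m+1/2}$ we have
\begin{equation}\label{eq-homotopy}
L_m^\tp=\dd G_m+G_m\dd,\qquad L_0^\tp=L^c_0-\tfrac12J_0,\qquad L_{-1}^\tp=L^c_{-1}.
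\end{equation}
On a $\Pi$-primary vector of $\W$ of weight $\mu$ we have
\begin{equation}\label{eq-ab}
L_0^\ab=\frac{|\mu+\rho|^2-|\rho|^2}{2\kappa},\qquad L_{-1}^\ab=\frac1\kappa\hat\mu_{-1}.
\end{equation}

The vectors $T^c,J,G^\pm$ are $\Gamma$-invariant. Hence \eqref{eq-homotopy} holds on the twisted modules $M_i:=\Hh_i\otimes\Ff_i$, where $\Ff_i$ is the irreducible $\sigma_i$-twisted Fock module. These modules are unitary, and $G^+_r$ is again adjoint to $G^-_{-r}$. Indeed the modes of $G^\pm$ are given by the same formulas as on $\W$: a correction from normal ordering would be linear in $\psi$, and $\p$ has no zero weight for $\ft^{\sigma_i}$.

\subsection{Harmonic vectors}

Each of $L_0^c\pm\frac12J_0$ is half the anticommutator of an operator with its adjoint. So on $\W$ and on $M_i$ these operators are diagonalizable and non negative. We call a vector \emph{harmonic} if it is killed by $L_0^\tp$. Harmonic vectors are killed by $\dd$, and $J_0\geq0$ on the space of harmonic vectors. This space is stable under $\Pi$.

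\begin{lem}\label{lem-u}
Each $M_i$ contains a non zero $\Pi$-primary harmonic vector $u_i$ on which $J_0$ takes its least eigenvalue among harmonic vectors.
\end{lem}

\proof
In the lowest eigenspace of $L_0$, the highest weight for $\ft^{\sigma_i}$ has multiplicity one. The operators $\dd$ and $G_0$ preserve this line and change the ghost number, so they kill it. Thus non zero harmonic vectors exist. The eigenvalues of $J_0$ on them are non negative and form a discrete set, so there is a least one. Its eigenspace is stable under $\Pi$, and we take in it a weight vector with lowest $L_0$.
\endproof

The module $\W$ contains some explicit harmonic vectors. For $\beta\in Q^\vee$ let $v_\beta\in L_\ell(\g)$ be the extremal vector of weight $\ell\beta$. For every positive root $\alpha$, take the vector of lowest energy and of weight $\alpha(\beta)\alpha$ in the Fock space of the pair $\psi^{\g_\alpha},\psi^{\g_{-\alpha}}$. Let $|\beta\rangle\in\Ff$ be the product of these vectors, and set
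\[
\epsilon_\beta:=v_\beta\otimes|\beta\rangle .
\]
Since $\sum_{\alpha>0}\alpha(\beta)\alpha=h^\vee\beta$, the vector $\epsilon_\beta$ is $\Pi$-primary of weight $\kappa\beta$. Its ghost number is $-2(\rho|\beta)$ and its energy for $T^{\mathrm{Sug}}+T^\Ff$ is $\kappa|\beta|^2/2$. So it is killed by $L_0^c$ and $J_0$, and by unitarity
\begin{equation}\label{eq-eps}
L_0^\tp\epsilon_\beta=L_{-1}^\tp\epsilon_\beta=0 .
\end{equation}
It follows that $L_{-1}\epsilon_\beta=\hat\beta_{-1}\epsilon_\beta$, so that $Y(\epsilon_\beta,t)$ has the usual form of a lattice vertex operator. For $\Pi$-primary $a\in\W$ of weight $\mu$ we get
\begin{equation}\label{eq-lattice}
Y(\epsilon_\beta,t)a=t^{(\beta|\mu)}\bigl(E_\beta a+O(t)\bigr),
\end{equation}
where $E_\beta a$ is $\Pi$-primary of weight $\mu+\kappa\beta$, and $E_\beta E_{-\beta}$ is a non zero scalar.

\subsection{Screening currents}

\begin{defi}
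For each simple root set $c_i:=\psi^{f_i}$ and $s_i:=G_{-1}c_i$. We call the $s_i$ the \emph{screening currents}. We denote by $\mathcal P$ the algebra generated by the modes of all the $c_i$ and $s_i$.
\end{defi}

Both vectors are $\Pi$-primary of weight $-\alpha_i$, and are killed by $L_0^\ab$ by \eqref{eq-ab}. Hence $c_i$ is harmonic. The vector $s_i$ is a non zero multiple of $\hat f_i$, it is primary for $T$, and
\begin{equation}\label{eq-descent}
\dd s_i=L^\tp_{-1}c_i,\qquad G_{-1}s_i=0,\qquad L_0^\tp s_i=s_i,\qquad J_0s_i=-\frac{|\alpha_i|^2}{\kappa}s_i .
\end{equation}
The group $\Gamma$ permutes the $c_i$ and the $s_i$.

The next lemma rests on Kostant's argument, which in this context computes semi-infinite cohomology \cite{FF,HT}.

\begin{lem}\label{lem-gap}
Let $a\in\W$ be obtained from $c_i$ by applying $k\geq1$ modes of screening currents. Then all the eigenvalues of $L_0^\tp$ occurring in $a$ are positive. If we start from $s_i$ instead, they are greater than $1$.
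\end{lem}

\proof
We first describe the $\Pi$-primary harmonic vectors. Let $\hat\rho_{\mathrm{aff}}:=h^\vee\Lambda_0+\rho$. Using $L_0$, we attach to a monomial of $\Ff$ the affine weight $\rho'$ given by $\hat\rho_{\mathrm{aff}}$ minus a sum of distinct positive real roots. The set of these weights is stable under the affine Weyl group, and so is the set of weights $\Lambda'$ of $L_\ell(\g)$. By \eqref{eq-ab}, each component $(\Lambda',\rho')$ of a $\Pi$-primary harmonic vector satisfies
\[
|\Lambda'+\rho'|^2=|\Lambda|^2,\qquad\text{where }\Lambda:=\ell\Lambda_0+\hat\rho_{\mathrm{aff}} .
\]
The dominant conjugate of $\Lambda'+\rho'$ is $\Lambda-\gamma$, with $\gamma$ a sum of positive roots. We have $|\Lambda|^2-|\Lambda-\gamma|^2=(\gamma|\Lambda)+(\gamma|\Lambda-\gamma)$, which is positive unless $\gamma=0$. Therefore $(\Lambda',\rho')$ is the image of $(\ell\Lambda_0,\hat\rho_{\mathrm{aff}})$ under an element $t_\beta w$, with $\beta\in Q^\vee$ and $w$ in the finite Weyl group.

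The corresponding weight space is a line, spanned by a harmonic vector. Its factor in $L_\ell(\g)$ has weight $\ell\beta$, its total weight is $\kappa\beta+w\rho-\rho$, and its ghost number is $\mathrm{length}(w)-2(\rho|\beta)$. These three invariants are preserved by $\Pi$, and the harmonic subspace is generated over $\Pi$ by these lines.

The vector $a$ has ghost number one, and the weights of its factors in $L_\ell(\g)$ are non positive combinations of simple roots. If $\ell\beta$ is such a combination and $\beta\neq0$, then $-2(\rho|\beta)\geq2$. So $a$ is orthogonal to all harmonic vectors, except possibly those with $\beta=0$ and $w$ a simple reflection. The weight of the latter is minus a simple root, and the weight of $a$ is not. This proves the first claim.

The operator $G_{-1}$ is a derivation of $\W$ which kills the screening currents, so it commutes with their modes. It sends $c_i$ to $s_i$ and raises $L_0^\tp$ by one. This gives the second claim.
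\endproof

We also need a variant of the exhaustion by principal subspaces of Feigin and Stoyanovsky \cite{FSt}.

\begin{lem}\label{lem-exhaust}
Every finite dimensional subspace of $\W$ is contained in $\mathcal P\epsilon_\beta$ for some $\beta\in Q^\vee$.
\end{lem}

\proof
Taking commutators, we see that $\mathcal P$ contains all the modes of $\hat x$ and $\psi^x$ for $x\in\n^-$. Let $\beta$ be a large multiple of a regular dominant element of $Q^\vee$. Let $\Ff_{\leq E}$ be the part of $\Ff$ of energy at most $E$ for $T^\Ff$.

The modes of $\psi^{\n^-}$ remove any of the fermions occurring in $|\beta\rangle$, and create all those of the opposite type. So $\mathcal P\epsilon_\beta$ contains $v_\beta\otimes\Ff_{\leq E}$ when $\beta$ is large. Since $\Ff_{\leq E}$ is stable under $t\n^-[t]$, which acts diagonally, $\mathcal P\epsilon_\beta$ contains
\[
\bigl(U(t\n^-[t])v_\beta\bigr)\otimes\Ff_{\leq E}.
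\]
The vector $v_\beta$ is killed by $\n^+[t]$ and $t\ft[t]$, so the first factor is the Demazure module generated by $v_\beta$. Any given element of the affine Weyl group lies below all sufficiently long ones in the Bruhat order. Hence these Demazure modules exhaust $L_\ell(\g)$.
\endproof

\section{The abelian part of a conformal block}\label{sec-abelian}

The global modes of the fermions form a maximal isotropic subspace among the local ones. Consequently the blocks of $\bigotimes\Ff_i$ form a line bundle $\mathcal D$ on $S$, a determinant of cohomology, concentrated in a single ghost number. A section $\Phi$ of $\VV^\dagger\otimes\mathcal D$ is a block of $\W$, and \ref{B3} gives the tensor product connection. In this section we study the restriction of $\Phi$ to $\Pi$.

\subsection{Blocks of the Heisenberg algebra}

Fix weights $\lambda_i\in\ft^{\sigma_i}$ at the $x_i$ and weights $\mu_j\in\ft$ at the $y_j$. Consider the blocks $\varphi$ of the corresponding Fock modules of $\Pi$, over the base $C_K$. Let $\fa:=(q_*\Oo_{\Xt}\otimes\ft)^\Gamma$. Define $\fa_\Aa$ and $\fa_\Ll=\bigoplus_i\fa_{\Ll_i}$ as we did for $\h$, and let $\fa_{\mathcal O}\subset\fa_\Ll$ consist of the regular sections.

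A section of $\fa$ with poles only at the $x_i$ and $y_j$ acts on $\varphi$ by a scalar. This scalar comes from the term $\partial\hat\rho$ in $T^\ab$ and the changes of coordinate from $z$ to the $t_i$. It is a linear function of the expansions of the section at the $x_i$, independent of the weights. The constant sections $\ft^\Gamma$ thus impose a condition on the sum of the weights, which we assume to hold.

Shrinking $S$, we choose a complement $\fc$ to $\fa_\Aa+\fa_{\mathcal O}$ in $\fa_\Ll$, spanned by polar monomials. Its elements commute, and $\fc\cong H^1(X,\fa)$ is dual to the space of $\Gamma$-invariant holomorphic $\ft$-valued one-forms on $\Xt$. Let $\mathbf 1$ be the product of the highest weight vectors. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\varphi\longmapsto\theta(\xi):=\varphi(e^\xi\mathbf 1),\qquad\xi\in\fc,
\]
identifies blocks with formal power series on $\fc$.

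Let $\fe$ be the Heisenberg Lie algebra of operators on power series spanned by the scalars, the linear functions and the constant vector fields. Decomposing $b\in\fa_\Ll$ along $\fa_\Aa+\fc+\fa_{\mathcal O}$ gives
\begin{equation}\label{eq-R}
\varphi(b\,e^\xi\mathbf 1)=(R(b)\theta)(\xi)\qquad\text{with }R(b)\in\fe .
\end{equation}
The vector field in $R(b)$ is the component of $b$ in $\fc$. Only the scalar term depends on the weights, and it is an affine function of them.

Let $\fa_\Aa^\perp\subset\fa_\Ll$ be the orthogonal of $\fa_\Aa$ for the cocycle. It consists of those $b$ such that $db$ is the expansion of a form regular on $\Xt^*$. Such a $b$ acts on blocks, and it does so by $R(b)$. The quotient of $\fa_\Aa^\perp$ by $\fa_\Aa$ and the local constants is $H^1_{\mathrm{dR}}(\Xt,\ft)^\Gamma$. This space has dimension $2\dim\fc$, and on it the cocycle is the non degenerate cup product. Therefore $R$ induces an isomorphism
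\begin{equation}\label{eq-H1}
H^1_{\mathrm{dR}}(\Xt,\ft)^\Gamma\cong\fe/\CC .
\end{equation}

We next compute the connection along $y_j$. Choose a section $b_j$ of $\fa$ whose only pole on $X^*$ is at the image of $y_j$, with polar part $\mu_j/(z-z_j)$. We take $b_j$ linear in $\mu_j$ and depending regularly on $y_j$. By \eqref{eq-ab} and the identity satisfied by $b_j$, horizontal sections are the solutions of
\begin{equation}\label{eq-ode}
\frac{\partial\theta}{\partial z_j}=\frac1\kappa\bigl(-R(b_j)+r_j\bigr)\theta .
\end{equation}
Here $r_j$ is a scalar, polynomial of degree at most two in the weights, and zero when $\mu_j=0$. At $y_j=y_k$ the only singularity of \eqref{eq-ode} is the term $(\mu_j|\mu_k)/(z_j-z_k)$ of $r_j$. It follows that parallel transport along a path of $y_j$ is an element of $\exp(\fe)$, that is an operator
\begin{equation}\label{eq-transport}
\theta(\xi)\longmapsto e^{l(\xi)}\theta(\xi+p)
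\end{equation}
with $l$ an affine function. By the residue theorem, $p\in\fc$ is the functional $\omega\mapsto\kappa^{-1}\int(\mu_j|\omega)$ on holomorphic forms.

In all directions $\nabla$ normalizes $\fe$. Along the $y_j$ this is \eqref{eq-ode}, and along $S$ it holds because $\partial+L^\ab(v)$ normalizes $\fa_\Aa^\perp$ up to scalars. An operator commuting with $\fe$ is a scalar. So $\nabla_\partial-\partial$ is a differential operator of degree at most two in $\fe$, and $\nabla$ preserves entire functions.

\subsection{Splitting a weight}

We now assume that $\mu_j\in Q$. Let $a$ be a tensor product of $\Pi$-primary vectors with the given weights, taken in $M_i$ at $x_i$ and in $\W$ at $y_j$. By \ref{B2}, the restriction of $\Phi$ to the Fock modules generated by $a$ is a block of $\Pi$. We denote the corresponding power series by $\theta_\Phi[a]$. The $N=2$ algebra commutes with $\Pi$, so it acts on the space of such $a$. From $T=T^\tp+T^\ab$, and from \ref{B2} applied to $G^+$, we obtain
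\begin{equation}\label{eq-basic}
\nabla_\partial\,\theta_\Phi[a]=\theta_{\nabla_\partial\Phi}[a]+\theta_\Phi[L^\tp(v)a],\qquad\qquad\theta_\Phi[\dd a]=0 .
\end{equation}
Here $\partial$ is any vector field on $C_K$, and $\dd$ acts on all the factors.

We use the following operation. Let $y_0$ be one of the $y_j$, or a new point carrying the vacuum vector, and let $\mu$ be its weight. For $\nu\in\ft$, leave the weight $\mu-\nu$ at $y_0$ and put the weight $\nu$ at a moving point $y$. After division by $(z(y)-z(y_0))^{(\nu|\mu-\nu)/\kappa}$, equation \eqref{eq-ode} for $y$ is regular at $y=y_0$.

Suppose that $\nu=\kappa\beta$ with $\beta\in Q^\vee$. Insert $\epsilon_\beta$ at $y$, and replace the vector $a_0$ at $y_0$ with $E_\beta^{-1}a_0$. The resulting series is horizontal in $y$ by \eqref{eq-eps} and \eqref{eq-basic}, and its normalized value at $y=y_0$ is $\theta_\Phi[a]$ by \eqref{eq-lattice}. In view of \ref{B1} we have shown the following.
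\begin{itemize}
\item[$(\star)$] For $\nu\in\kappa Q^\vee$, the formal solution with initial value $\theta_\Phi[a]$ has Taylor coefficients in $\xi$ which are rational functions of $y$, regular as long as the points have distinct images in $X^*$.
\end{itemize}
The same holds if several weights are split at once.

\begin{lem}\label{lem-entire}
The series $\theta_\Phi[a]$ is an entire function on $\fc$, depending holomorphically on the point of $C_K$.
\end{lem}

\proof
Choose new points $p_1,\dots,p_r$ and elements $\beta_k\in Q^\vee$ such that the functionals $\omega\mapsto(\beta_k|\omega/dz)(p_k)$ form a basis of $\fc$. The map sending $(y'_k)$ to $P(y'):=\sum_k\int_{p_k}^{y'_k}(\beta_k|-)$ identifies a small polydisc around $(p_k)$ with a neighbourhood $B$ of $0\in\fc$. Split the weight $m\kappa\beta_k$ off $p_k$, where $m$ is a positive integer. By \eqref{eq-transport}, the value at $\xi=0$ of the normalized formal solution is $\theta_\Phi[a](mP(y'))$ times a nowhere vanishing holomorphic function on the polydisc. By $(\star)$ this value is holomorphic on the polydisc. So $\theta_\Phi[a]$ extends holomorphically to $mB$ for every $m$. The argument is locally uniform on $C_K$.
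\endproof

Let now $\gamma$ be a loop in $\Xt^*$ which leaves $y_0$ and returns to it along the same ray, and otherwise avoids the $\Gamma$-orbits of $y_0$ and of the $y_j$. Let $H_\gamma(\nu)\in\exp(\fe)$ be the normalized parallel transport of the weight $\nu$ along $\gamma$. It has the following properties.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} We have $H_\gamma(\nu)=\exp(A_\gamma(\nu)+B_\gamma(\nu))$, with $A_\gamma(\nu)\in\fe$ linear in $\nu$ and $B_\gamma(\nu)\in\CC$ quadratic in $\nu$. This follows from \eqref{eq-ode}, since commutators in $\fe$ are scalars.
\item\label{H2} Under \eqref{eq-H1}, the class of $A_\gamma(\nu)$ is a fixed non zero multiple of the Poincar\'e dual of $\gamma\otimes\nu$. Indeed, by the residue theorem the integral along $\gamma$ of the section $b_j$ in \eqref{eq-ode} pairs with $b\in\fa_\Aa^\perp$ to give $\pm\int_\gamma(\nu|db)$.
\item\label{H3} For $\nu\in\kappa Q^\vee$ the operator $H_\gamma(\nu)$ fixes every $\theta_\Phi[a]$. This follows from $(\star)$ and Lemma \ref{lem-entire}.
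\item\label{H4} If $y_0=y_j$, then $H_\gamma(\mu_j)$ is the monodromy of $\nabla$ obtained by moving $y_j$ along $\gamma$, because the weight left behind is zero.
\end{enumerate}

\subsection{Finiteness of the monodromy}

\begin{prop}\label{prop-finite}
Assume that the $\theta_\Phi[a]$ are not all zero. Then they are sections of a holomorphic vector bundle $\Theta$ of finite rank on $C_K$ which is stable under $\nabla$. After shrinking $S$ there are a finite \'etale covering $Y\to C_K$ and a line bundle with connection $\mathcal M$ on $S$ such that $\Theta|_Y$ is the pullback of $\mathcal M^{\oplus r}$, for some $r$.
\end{prop}

\proof
Let $\Lambda\subset\exp(\fe)$ be the group generated by the $H_\gamma(\nu)$ with $\nu\in\kappa Q^\vee$. Locally on $C_K$ its generators vary holomorphically. We claim that they are horizontal.

Let $H$ be one of them and set $E:=[\nabla_\partial,H]H^{-1}\in\fe$. By \eqref{eq-basic} the $\Oo$-span of the $\theta_\Phi[a]$ is stable under $\nabla$. So \ref{H3} implies that $E$ kills it, and so do the conjugates of $E$ under $\Lambda$. These conjugates differ from $E$ by scalars, which must vanish on the dense open set where some $\theta_\Phi[a]$ is non zero. By \ref{H2} the classes of the elements of $\Lambda$ span $\fe/\CC$. Hence $E$ is central, and therefore zero.

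By \ref{H3} again, $\Lambda$ contains no scalar other than $1$. It is thus isomorphic to its image in $\fe/\CC$, which is the lattice coming from $H_1(\Xt,\ZZ)\otimes Q^\vee$. On the above open set, $\Lambda$ consists of all the elements over this lattice which fix the $\theta_\Phi[a]$. So $\Lambda$ is a local system of groups on $C_K$.

The translation parts of $\Lambda$ form the period lattice of the compact Prym torus $\fc/\Lambda$. Let $\Theta$ be the space of entire functions fixed by $\Lambda$. These are the sections of a line bundle on $\fc/\Lambda$ whose Chern class is non degenerate by \eqref{eq-H1}. At some point of the connected space $C_K$ this line bundle has a non zero section, so it is ample everywhere. Hence $\Theta$ is a vector bundle. It contains the $\theta_\Phi[a]$, and it is stable under $\nabla$ since $\Lambda$ is horizontal.

The centralizer of $\Lambda$ in $\exp(\fe)$ acts on $\Theta$ through the theta group $\mathcal G$. This is an extension of a finite abelian group by $\CC^*$, and it acts irreducibly \cite{Mum}. The monodromy of $\Theta$ normalizes $\mathcal G$, and the automorphisms of $\mathcal G$ which fix $\CC^*$ form a finite group. By Schur's lemma the projective monodromy of $\Theta$ is finite.

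Along a fibre of $C_K\to S$ the connection is flat, and we claim that there its monodromy is finite. Choose a base point at which some $\theta=\theta_\Phi[a]$ is non zero. The fundamental group of the fibre is generated by loops which move one point at a time, so by \ref{H4} the monodromy is generated by finitely many operators $H=H_\gamma(\mu_j)$. Such an $H$ normalizes $\Lambda$, hence centralizes it, and so acts through $\mathcal G$.

By \ref{H1} we can write $H_\gamma(k\mu_j)=\exp(kA+k^2B)$. Choose $m>0$ with $m\mu_j\in\kappa Q^\vee$. Applying \ref{H3} with $k=m$ and $k=2m$ gives
\[
e^{mA}\theta=e^{-m^2B}\theta,\qquad e^{2mA}\theta=e^{-4m^2B}\theta .
\]
Therefore $e^{2m^2B}=1$, and $H^m$ multiplies $\theta$ by a root of unity. Some power of $H$ is a scalar on $\Theta$, so $H$ has finite order. Finitely many elements of finite order of $\mathcal G$ generate a finite group, which proves the claim.

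Shrink $S$ so that the fibre bundle $C_K\to S$ has a section. The kernel of the fibrewise monodromy and the image of $\pi_1(S)$ generate a subgroup of finite index in $\pi_1(C_K)$. Let $Y$ be the corresponding covering, which is algebraic by Riemann's existence theorem. The operators $\nabla_{\partial/\partial z_j}$ commute with the covariant derivatives along $S$, because in \eqref{eq-conn} they involve different tensor factors. So $\Theta|_Y$, with its connection, is pulled back from a bundle on $S$. That bundle has finite projective monodromy, and after shrinking it becomes $\mathcal M^{\oplus r}$.
\endproof

\section{Conformal blocks as holomorphic forms}\label{sec-forms}

\subsection{The screening forms}

At $x_i$, for $i\geq2$, we insert the vector $u_i$ of Lemma \ref{lem-u}. At $x_1$ we insert $u_1:=\epsilon_\beta$, for a $\beta$ to be chosen. This vector also satisfies Lemma \ref{lem-u}, since $J_0\epsilon_\beta=0$. Given simple roots $\alpha_{i_1},\dots,\alpha_{i_K}$ and a subset $I\subset\{1,\dots,K\}$, let $a_I$ be the tensor product of
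\[
u_i\ \text{ at }x_i,\qquad s_{i_j}\ \text{ at }y_j\text{ for }j\in I,\qquad c_{i_j}\ \text{ at }y_j\text{ for }j\notin I .
\]
The weights of $a_I$ do not depend on $I$.

\begin{prop}\label{prop-nonzero}
Fix a point of $S$. There exist $\beta$, integers $N\leq K$ and indices $i_1,\dots,i_K$ with the following property. For every non zero $\Phi$ in the fibre of $\VV^\dagger\otimes\mathcal D$ there is a subset $I$ of cardinality $N$ such that $\theta_\Phi[a_I]$ is not identically zero on the fibre of $C_K$.
\end{prop}

\proof
Consider the vectors $m\in\bigotimes_{i\geq2}M_i$ with $\Phi(\W\otimes m)=0$. They form a subspace stable under the global modes of the generating fields. Arbitrary poles are allowed at $x_1$, so global modes are dense among the local modes at the other points. The subspace is therefore a submodule of an irreducible module, and it is zero if $\Phi\neq0$. In other words $\Phi\mapsto\Phi(-\otimes u_2\otimes\dots\otimes u_n)\in\W^*$ is injective.

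Since $\VV$ has finite rank, this map stays injective when we restrict linear forms to a suitable finite dimensional subspace of $\W$. By Lemma \ref{lem-exhaust} we choose $\beta$ such that $\mathcal P\epsilon_\beta$ contains this subspace. By \ref{B1}, the values of $\Phi$ on $\mathcal P\epsilon_\beta\otimes u_2\otimes\dots\otimes u_n$ are combinations of expansion coefficients of functions of the form $\Phi(a_I)$. So for each $\Phi\neq0$ one of these functions is non zero, for some $K$, some indices and some $I$.

It remains to see that $K$, $N$ and the indices can be chosen independently of $\Phi$. By $\Gamma$-equivariance we may take the indices in a fixed set of representatives of the $\Gamma$-orbits of simple roots. Their restrictions to $\ft^\Gamma$ are linearly independent, so the condition on the sum of the weights determines how often each occurs. The ghost number of $\mathcal D$ determines $K-N$.
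\endproof

We fix these data. As $\VV$ has finite rank, finitely many subsets $I$ and finitely many positions of the points $y_j$ with $j\notin I$ suffice to detect every non zero $\Phi$. We extend these positions to sections over an \'etale neighbourhood of the chosen point of $S$. Each choice defines a closed subvariety of $C_K$ on which only the $y_j$ with $j\in I$ are free.

Apply Proposition \ref{prop-finite}, and let $Y'$ be the disjoint union of the preimages of these subvarieties in $Y$. It is smooth of relative dimension $N$ over $S$. All the $\theta_\Phi[a_I]$ lie in the same bundle $\Theta$, so a single line bundle $\mathcal M$ occurs.

\begin{defi}
The \emph{screening form} of $\Phi$ is the relative $N$-form on $Y'$, with values in $\mathcal M^{\oplus r}$, given on the components indexed by $I$ by
\[
\Omega_\Phi:=\theta_\Phi[a_I]\bigwedge_{j\in I}dz_j .
\]
\end{defi}

Injectivity is an open condition on $S$. After shrinking we may therefore assume that $\Phi\mapsto\Omega_\Phi$ is injective over every point. We may also assume that $Y'$ is the complement of a relative normal crossing divisor in a smooth projective family $\overline{Y}\to S$.

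\subsection{Horizontality}

\begin{prop}\label{prop-horizontal}
The map sending $\Phi$ to the cohomology class of $\Omega_\Phi$ on the fibres of $Y'$ is horizontal for the connection of $\mathcal M$ and the Gauss--Manin connection.
\end{prop}

\proof
Let $\partial$ be a vector field on $S$. On a component of $Y'$ indexed by $I$, lift it so that it kills $z_j$ for $j\in I$. The corresponding vector fields $v$ in \eqref{eq-basic} vanish at the $y_j$ with $j\in I$, and do not depend on these points. Define $G(v)$ from the $G_m$ as $L(v)$ is defined from the $L_m$. By \eqref{eq-homotopy} and \eqref{eq-basic},
\[
\nabla_\partial\,\theta_\Phi[a_I]-\theta_{\nabla_\partial\Phi}[a_I]
=\theta_\Phi[\dd G(v)a_I]+\theta_\Phi[G(v)\dd a_I]
=\theta_\Phi[G(v)\dd a_I].
\]
The $u_i$ and the $c_i$ are harmonic, hence killed by $\dd$. By \eqref{eq-descent}, the vector $\dd a_I$ is a signed sum over $j\in I$ of the vectors obtained from $a_{I\setminus\{j\}}$ by applying $L^\tp_{-1}$ at $y_j$. Using \eqref{eq-basic} once more we get
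\[
\theta_\Phi[G(v)\dd a_I]=\sum_{j\in I}\pm\nabla_{\partial/\partial z_j}\,\theta_\Phi[G(v)a_{I\setminus\{j\}}].
\]
All the terms are sections of $\Theta$, and in the trivialization of Proposition \ref{prop-finite} the operator $\nabla_{\partial/\partial z_j}$ is the ordinary derivative. So the covariant Lie derivative of $\Omega_\Phi$ along $\partial$ differs from $\Omega_{\nabla_\partial\Phi}$ by a fibrewise exact form. Integration over locally constant families of cycles concludes the proof.
\endproof

\subsection{Extension to the boundary}

We work over a fixed point of $S$, on a component of $Y'$ indexed by $I$. Let $x$ be one of the points $x_i$ or $y_j$, and let $u$ be the vector inserted there. We have $L_0^\tp u=h_0u$, where $h_0=1$ if $u$ is a screening current and $h_0=0$ otherwise.

Let $t$ be a coordinate of $X$ centred at $x$. Suppose that $k\geq1$ other points, carrying screening currents $s^{(1)},\dots,s^{(k)}$, approach $x$ with coordinates $\varepsilon w_1,\dots,\varepsilon w_k$. The $w_j$ and the remaining points are general and fixed. By $\Gamma$-equivariance we may assume that the $k$ points approach the chosen lift of $x$ to $\Xt$.

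We use $t$ in place of $z$ at these points. This changes neither $\Theta$ nor $\Omega_\Phi$, because screening currents are $\Pi$-primary, killed by $L_0^\ab$, and primary of conformal weight one for $T$. Let $\theta$ be the resulting coefficient of $\Omega_\Phi$.

\begin{lem}\label{lem-exponents}
In a horizontal frame of $\Theta$, the section $\theta$ is a convergent Puiseux series in $\varepsilon$. Its exponents have the form $h-h_0-k$, where $h$ is an eigenvalue of $L_0^\tp$ occurring in a vector obtained from $u$ by applying $k$ modes of screening currents.
\end{lem}

\proof
By \ref{B1}, the expansions in $\varepsilon$ of the Taylor coefficients of $\theta$ are obtained by applying
\[
Y(s^{(1)},\varepsilon w_1)\cdots Y(s^{(k)},\varepsilon w_k)
\]
at $x$, to vectors in the Fock module generated by $u$. Let $\theta^h$ be the formal series obtained by also projecting to the eigenspace $L_0^\tp=h$. The algebra $\Pi$ commutes with $L_0^\tp$ and normalizes the span of the modes of screening currents. So only the eigenvalues $h$ in the statement occur.

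The numbers $h-h_0$ are rational with bounded denominator, and finitely many of them contribute to each power of $\varepsilon$ in each Taylor coefficient. Thus $\theta=\sum_h\theta^h$ for the coefficientwise $\varepsilon$-adic topology. Set $\delta:=\nabla_{\varepsilon\,\partial/\partial\varepsilon}$. Equation \eqref{eq-basic} and the commutation rule
\[
[L_0^\tp,Y(a,t)]=Y\bigl((tL_{-1}^\tp+L_0^\tp)a,t\bigr)
\]
show that for every polynomial $p$
\begin{equation}\label{eq-spectral}
p(\delta)\theta=\sum_hp(h-h_0-k)\,\theta^h .
\end{equation}

The $\delta^m\theta$ are sections of the finite rank bundle $\Theta$, and their Taylor coefficients are meromorphic in a fixed root of $\varepsilon$. They therefore span a finite dimensional differential module $M$ over the field of such meromorphic germs. Its formal completion $\widehat M$ is closed for the coefficientwise topology.

Choose polynomials in \eqref{eq-spectral} which take the value $1$ at one exponent and vanish at more and more of the others. In the limit we find that $\theta^h\in\widehat M$ and $\delta\theta^h=(h-h_0-k)\theta^h$. By \eqref{eq-spectral} the $\theta^h$ span $\widehat M$. So $M$ has a regular singularity, and its formal horizontal sections $\varepsilon^{-(h-h_0-k)}\theta^h$ converge. The equality $\theta=\sum_h\theta^h$ is the required expansion.
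\endproof

\begin{prop}\label{prop-extend}
The form $\Omega_\Phi$ extends holomorphically to the fibres of $\overline Y$.
\end{prop}

\proof
In Lemma \ref{lem-exponents} we always have $h>h_0$. If $u$ is $c_i$ or $s_i$, this is Lemma \ref{lem-gap}. If $u=u_i$, it holds because screening currents strictly lower $J_0$ by \eqref{eq-descent}, whereas $J_0$ is minimal on $u_i$ among harmonic vectors.

Each component of a fibre of $Y'$ is a finite \'etale covering of the configuration space of $N$ points on $X$ minus the fixed points. Take the Fulton--MacPherson compactification of this space \cite{FM}. Its boundary is a normal crossing divisor. Each component of the boundary corresponds to $k\geq1$ moving points approaching a fixed point or another moving point. At a general point of such a component $\varepsilon$ is a local equation, and the product of the differentials of the moving points is $\varepsilon^k\,d\varepsilon/\varepsilon$ times a regular form in the other variables.

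By Lemma \ref{lem-exponents}, the form $\Omega_\Phi$ is $O(\varepsilon^{h-h_0})\,d\varepsilon/\varepsilon$ there, with $h-h_0>0$. Near any boundary point, pull it back to a polydisc obtained by extracting roots of the boundary coordinates. It is then holomorphic at the general point of each divisor, hence everywhere by Hartogs' theorem. So $\Omega_\Phi$ is square integrable, and a square integrable holomorphic form of top degree extends to every smooth compactification.
\endproof

\subsection{Conclusion}

\proof[Proof of Theorem \ref{thm-main}]
By Proposition \ref{prop-pinned} we may assume that $\Gamma$ acts by diagram automorphisms. Proposition \ref{prop-extend} and the choices made after Proposition \ref{prop-nonzero} give a fibrewise injective map from $\VV^\dagger\otimes\mathcal D\otimes\math c{M}^{-1}$ to $r$ copies of the bundle of holomorphic $N$-forms on the fibres of $\overline Y$.

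By Proposition \ref{prop-horizontal}, this map is horizontal after restriction of cohomology classes to $Y'$. The kernel of the restriction is a sub-variation of Hodge structure without classes of type $(N,0)$, because logarithmic forms inject in the cohomology of $Y'$ \cite[3.2.13]{Del}. Its orthogonal complement is a local system which contains all the classes of type $(N,0)$, and on which the restriction is injective. Hence the map is already horizontal in the cohomology of $\overline Y$. We take $\mathcal N:=\mathcal D\otimes\mathcal M^{-1}$, and for $Z$ the disjoint union of $r$ copies of $\overline Y$.
\endproof

\begin{cor}\label{cor-main}
Let $\VV^\dagger$ be a bundle of twisted conformal blocks on a smooth connected variety $S$.
\begin{enumerate}
\item Its projective monodromy is conjugate to a subgroup of the projective unitary group.
\item On a dense open subset of $S$, the local system $\End(\VV^\dagger)$ is a direct summand of the cohomology of a smooth projective family.
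\item The monodromy of $\End(\VV^\dagger)$ preserves a lattice over the ring of integers of a number field.
\end{enumerate}
\end{cor}

\proof
Let $S'\to S$ be the base change of Theorem \ref{thm-main}. We may assume that it is finite over a dense open subset $S^\circ\subset S$. On $S'$ the bundle $\VV^\dagger\otimes\mathcal N$ comes from a local system $\mathbb E\subset R^Nf_*\CC$ of type $(N,0)$. The Hermitian form
\[
\sqrt{-1}^{\,N^2}\int\Omega_\Phi\wedge\overline{\Omega_{\Phi'}}
\]
on $\mathbb E$ is positive definite, and it is horizontal because it is a cup product. The image of $\pi_1(S')$ has finite index in $\pi_1(S)$. So the projective monodromy over $S$ is relatively compact, which gives (1).

By Deligne's semisimplicity theorem \cite[4.2.6]{Del} and Poincar\'e duality, both $\mathbb E$ and $\mathbb E^*$ are direct summands of $R^Nf_*\CC$. The restriction of $\End(\VV^\dagger)$ to $S^\circ$ is a direct summand of the pushforward of $\mathbb E\otimes\mathbb E^*$. It is therefore a direct summand of the cohomology in degree $2N$ of $Z\times_{S'}Z\to S^\circ$. This is (2).

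A direct summand of a semisimple local system defined over $\ZZ$ is isomorphic to a summand defined over a number field, and the latter inherits an invariant lattice. Since $\pi_1(S^\circ)\to\pi_1(S)$ is surjective, we obtain (3).
\endproof

\end{document}
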